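\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\supp}{\operatorname{supp}}

\title[The relative form of Yau's problem]
{Complex Balls That Cannot Be Closed Up:\\
The Relative Form of Yau's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
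For every \(n\ge2\) we construct a closed ball, immersed in \(\C^n\),
whose interior is not biholomorphic to an open subset of any compact
complex space. Such balls appear under arbitrarily small smooth almost
complex perturbations of any complex structure. Hence the relative
form of Yau's problem has a negative answer on every closed almost
complex manifold of real dimension at least four.
\end{abstract}

\maketitle

\section{Introduction}

A compact Riemann surface with boundary always lies in a closed one,
namely its double. In higher dimensions, producing closed complex
manifolds is much harder. Yau \cite[Problem~52]{Yau1993} asked whether
every closed almost complex manifold of real dimension at least six
carries a complex structure. Constructions have recently been given
for \(S^6\) (see \cite{Engel2026,Viaclovsky2026}), and Qian--Tang
\cite{QianTang2026} showed that on an open manifold every almost
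complex structure is homotopic to an integrable one.

General existence theorems for geometric structures usually come with
a relative version. For instance, the theorem of
Borman--Eliashberg--Murphy \cite{BEM2015} produces contact structures
on closed manifolds while keeping a given contact structure near a
closed subset. The corresponding \emph{relative form of Yau's problem}
is the following. Suppose that an almost complex structure on a closed
manifold is integrable near a closed set. Is there a complex structure
that agrees with it near that set? In this paper, we show that the
answer is negative on every closed almost complex manifold of real
dimension at least four, already when the closed set is a ball. It
stays negative if the topology outside the ball may be changed at will.
We do not settle Yau's original problem, in which nothing is
prescribed.

Several obstructions were known before. Rossi \cite{Rossi1965} found
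complex structures near \(S^3\) that cannot be filled in on the
pseudoconvex side. Di~Scala--Kasuya--Zuddas \cite{DKZ2018} showed that
their non-K\"ahler complex structures on \(\R^4\), which contain
compact curves, have no smooth compactification. Both results concern
complex dimension two. In the range of Yau's problem, Tang--Yan
\cite{TangYan2026} gave a complex structure on a non-contractible open
subset of \(S^6\) that extends to \(S^6\) as an almost complex
structure, but not as an integrable one. In the opposite direction,
every relatively compact domain in a Stein manifold is an open subset
of a projective manifold \cite{Stout1984,DLS1994}. Our examples are
contractible, have no compact curves, and carry holomorphic functions
that give local coordinates at every point.

Write \(J_0\) for the standard complex structure on \(\C^n\).
Our main result is as follows.

\begin{theorem}\label{thm:main}
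Let \(n\ge2\). There are a smooth family \((J_t)_{0\le t<t_0}\) of
almost complex structures on \(\C^n\), equal to \(J_0\) outside a fixed
compact set, and smoothly embedded closed \(2n\)-balls \(B_t\),
\(0<t<t_0\), contained in a fixed compact set, such that for
\(0<t<t_0\):
\begin{enumerate}
\item \(J_t\) is integrable near \(B_t\), and a neighbourhood of
\(B_t\) has a \(J_t\)-holomorphic immersion into \(\C^n\);
\item there are distinct points \(p_t,q_t\in\Int B_t\) such that
\[
 f(p_t)=f(q_t)
\]
for every holomorphic map \(f\) from \((\Int B_t,J_t)\) to a compact
complex manifold of dimension at most \(n\).
\end{enumerate}
In particular, \((\Int B_t,J_t)\) is not biholomorphic to an open
subset of any compact complex space.
\end{theorem}

No K\"ahler assumption is made on the target. The bound on its
dimension, however, cannot be dropped, and for \(n=2\) it is sharp.

\begin{proposition}\label{prop:twistor}
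For all sufficiently small \(t>0\), the ball \((\Int B_t,J_t)\)
constructed for Theorem~\ref{thm:main} embeds holomorphically, as a
locally closed submanifold, in a compact complex manifold of dimension
\(n(n+1)/2\).
\end{proposition}

Here is the idea of the proof of Theorem~\ref{thm:main}. We place a
small round sphere \(\Sigma\) of real codimension two in the hollow
part of a Hartogs figure. Away from \(\Sigma\), the structure \(J_t\)
has multivalued holomorphic coordinates, which change by a translation
of length \(t\) along a meridian of \(\Sigma\). The ball \(B_t\)
contains the Hartogs figure and has a finger that goes once around
\(\Sigma\). Because of the translation, the tip of the finger has the
same coordinates as another point of the ball.

If holomorphic maps to a compact manifold \(X\) extended over the
hollow part, they could not separate these two points. Such an
extension need not exist, as Hopf manifolds show. It is enough,
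though, to extend over the hyperplane slices outside a polar set of
parameters. For \(n=2\) this is contained in the main theorem of
Ivashkovich \cite{Ivashkovich2004}; compact singularities of maps
between threefolds were treated by Ivashkovich--Shiffman
\cite{IvashkovichShiffman2000}. We follow Ivashkovich's method, which
combines his continuity principle with a harmonic function measuring
the volumes of the slices. For \(n>2\), a Gauduchon metric controls
only the volume of the image of a slice. We pass to the volume of its
graph by the integration by parts of Chern--Levine--Nirenberg
\cite{CLN1969}.

Since the construction takes place in a bounded region of \(\C^n\), it
can be inserted into any manifold.

\begin{corollary}\label{cor:relative}
Let \((M,J)\) be an almost complex manifold of real dimension
\(2n\ge4\).
\begin{enumerate}
\item For every nonempty open set \(U\subset M\), there is a homotopy,
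compactly supported in \(U\), from \(J\) to an almost complex structure
\(J'\) that is integrable near a closed ball \(B\subset U\), such that
\((\Int B,J')\) is not an open subset of any compact complex space.
If \(J\) is integrable on \(U\), then \(J'\) can be taken arbitrarily
\(C^\infty\)-close to \(J\).
\item If \(M\) is connected and noncompact and \(J\) is integrable,
then \(J\) is homotopic, through almost complex structures, to a
complex structure containing such a ball.
\end{enumerate}
\end{corollary}

In part~(1), the set \(U\) can be chosen disjoint from any given
proper closed subset of \(M\). So the relative form of Yau's problem
cannot be repaired by requiring the prescribed data to contain some
fixed model. In this sense complex structures have no analogue of the
overtwisted disc. By \cite{QianTang2026}, part~(2) applies in every
homotopy class of almost complex structures on a connected open
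manifold.

Section~\ref{sec:model} sets up the Hartogs figure and the sphere
\(\Sigma\). The structures \(J_t\) and the balls \(B_t\) are built in
Section~\ref{sec:construction}. Section~\ref{sec:extension} contains
the extension argument, and Section~\ref{sec:proof} deduces
Theorem~\ref{thm:main} and Corollary~\ref{cor:relative}.
Proposition~\ref{prop:twistor} is proved in
Section~\ref{sec:twistor}.

\section{A Hartogs figure and a linking form}\label{sec:model}

We collect here the objects that do not depend on \(t\). The first is
a smooth ball that contains a Hartogs figure but misses part of its
hollow. The second is a one-form, supported in the missed part, whose
periods are linking numbers with a sphere.

\subsection{The figure and the initial ball}

Put \(k=n-1\ge1\), and write points of \(\C^n\) as
\((s,w)\in\C\times\C^k\). Let \(P_r\subset\C^k\) be the open polydisc
of radius \(r\) about the origin, and set
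\[
 D=\{|s|<3\},\qquad D_0=\{|s+2|<\tfrac12\},\qquad
 A=P_3\setminus\overline{P_1}.
\]
The Hartogs figure, its hull and its hollow are
\[
 H=(D_0\times P_3)\cup(D\times A),\qquad
 \widehat H=D\times P_3,\qquad
 V=(D\setminus\overline{D_0})\times P_1 .
\]
The sets \(H\) and \(V\) are disjoint connected open subsets of
\(\widehat H\). The real segment
\[
 C=[-2,0]\times\{0\}\subset\widehat H
\]
joins a point of \(H\) to the origin, which lies in \(V\).

\begin{lemma}\label{lem:ball}
There is a smoothly embedded closed ball \(K\subset\C^n\) such that
\(\overline H\cup C\subset\Int K\) and \((2,0)\notin K\).
\end{lemma}

\begin{proof}
Choose a smooth function \(\psi:\C^k\to[0,3]\), compactly supported in
\(P_1\), with \(\psi(0)=3\). Let
\[
 K=\Bigl\{(s,w):|s+\psi(w)|^2+\frac{|w|^2}{9k}\le16\Bigr\}.
\]
The diffeomorphism \((s,w)\mapsto(s+\psi(w),w)\) takes \(K\) onto a
solid ellipsoid. On \(\overline{P_3}\) we have \(|w|^2\le9k\), so for
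the inclusion it suffices to check that \(|s+\psi(w)|\le3\) on
\(\overline H\cup C\). For \(s\in\overline{D_0}\),
\[
 |s+\psi(w)|\le|s+2|+|\psi(w)-2|\le\tfrac52 .
\]
For \(s\in\overline D\) and \(w\notin P_1\) we have \(\psi(w)=0\).
On \(C\) we have \(s+\psi(0)\in[1,3]\). Finally,
\(|2+\psi(0)|^2=25>16\).
\end{proof}

\subsection{The sphere and the linking form}

Choose a round open ball \(O\) centred at \((2,0)\) with
\(\overline O\subset V\setminus K\). Let \(\Sigma\subset O\) be a round
\((2n-2)\)-sphere with the same centre, and let \(N\subset O\) be a
small closed tubular neighbourhood of \(\Sigma\).

A M\"obius transformation of \(S^{2n}=\C^n\cup\{\infty\}\) takes
\(\Sigma\) to \(\R^{2n-2}\cup\{\infty\}\). In cylindrical coordinates
\((y,r,\theta)\in\R^{2n-2}\times\R_{>0}\times\R/\Z\) about this
subspace, the Euclidean metric is
\[
 r^2\Bigl(\frac{|dy|^2+dr^2}{r^2}+4\pi^2\,d\theta^2\Bigr).
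\]
We thus have a conformal identification
\begin{equation}\label{eq:conformal}
 S^{2n}\setminus\Sigma\cong\HH^{2n-1}\times\R/\Z,
\end{equation}
where \(\HH^{2n-1}\) is real hyperbolic space. For a loop \(\gamma\) in
\(\C^n\setminus\Sigma\), put
\(\operatorname{lk}(\gamma)=\int_\gamma d\theta\in\Z\).

\begin{lemma}\label{lem:form}
There is a smooth real one-form \(\alpha\) on \(\C^n\), supported in
\(O\) and closed on \(\C^n\setminus N\), such that
\(\int_\gamma\alpha=\operatorname{lk}(\gamma)\) for every loop
\(\gamma\) in \(\C^n\setminus N\).
\end{lemma}

\begin{proof}
Take a concentric ball \(O'\Subset O\) containing \(N\). Since
\(2n\ge4\), the complement of \(\overline{O'}\) is simply connected,
so \(\theta\) has a real-valued lift \(\widetilde\theta\) there. Choose
a smooth function \(\eta\) that vanishes near \(\overline{O'}\) and
equals \(1\) near \(\C^n\setminus O\). Choose a smooth function
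\(\lambda\) that vanishes near \(\Sigma\) and equals \(1\) off \(N\).
Then \(\alpha=\lambda\bigl(d\theta-d(\eta\widetilde\theta)\bigr)\) has
the required properties.
\end{proof}

Note that \(\alpha\) vanishes on a neighbourhood of \(K\).

\section{Construction of the complex balls}\label{sec:construction}

In this section, the form \(\alpha\) is used to deform \(J_0\). We then
move \(K\) by an isotopy of the hollow \(V\), so that the holomorphic
coordinates of the deformed structure take the same value at two
points of the moved ball.

\subsection{The almost complex structures}

Let \(e=(1,0)\in\C\times\C^k\). For \(0\le t<\|\alpha\|_\infty^{-1}\),
define real-linear automorphisms of the tangent spaces of \(\C^n\) by
\begin{equation}\label{eq:Jt}
 L_tv=v+t\,\alpha(v)\,e,\qquad J_t=L_t^{-1}J_0L_t .
\end{equation}
This is a smooth family of almost complex structures, starting at
\(J_0\) and equal to \(J_0\) outside \(O\). If \(\rho\) is a local
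primitive of \(\alpha\), then \(L_t\) is the differential of
\(x\mapsto x+t\rho(x)e\), and this map is a \(J_t\)-holomorphic chart.
Thus \(J_t\) is integrable on \(\C^n\setminus N\).

\subsection{The balls and their coordinates}

\begin{proposition}\label{prop:construction}
There are a point \(q\in C\setminus\{0\}\), a compact set
\(Q\subset\C^n\setminus N\), a function
\(\kappa\in C_c^\infty(V,\R)\), and, for all small \(t>0\),
diffeomorphisms \(\Phi_t\) of \(\C^n\), isotopic to the identity with
compact support in \(V\), such that \(\Phi_t(K)\subset Q\) and the map
\[
 F_t=\Phi_t+t\kappa e:\C^n\longrightarrow\C^n
\]
has the following properties:
\begin{enumerate}
\item[(a)] near \(K\), we have \(\Phi_t^*\alpha=d\kappa\) and
\(dF_t=L_t\circ d\Phi_t\);
\item[(b)] \(F_t=\Id\) on \(H\);
\item[(c)] \(F_t(C)\subset\widehat H\);
\item[(d)] \(F_t(0)=F_t(q)=0\).
\end{enumerate}
\end{proposition}

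\begin{proof}
Fix a round open ball \(b\) about \(0\) with
\(\overline b\subset V\cap\Int K\), and a point
\(q\in(C\cap b)\setminus\{0\}\).

\smallskip
\noindent\emph{Step 1. Dragging \(q\) around \(\Sigma\).}
The open set \(V'=V\setminus(N\cup\{0\})\) is connected and contains a
meridian of \(\Sigma\). Choose a smooth loop \(\gamma:[0,1]\to V'\),
based at \(q\), with \(\operatorname{lk}(\gamma)=1\). Extend its
velocity to a time-dependent vector field \(\xi_\tau\) supported in a
fixed compact subset of \(V'\). The resulting isotopy \(\Psi_\tau\)
satisfies \(\Psi_\tau(q)=\gamma(\tau)\). Put
\[
 \kappa=\int_0^1\alpha(\xi_\tau)\circ\Psi_\tau\,d\tau .
\]
This function has compact support in \(V'\). Since \(d\alpha=0\) on
\(V'\), Cartan's formula gives
\begin{equation}\label{eq:kappa}
 \Psi_1^*\alpha=\alpha+d\kappa,\qquad
 \kappa(0)=0,\qquad \kappa(q)=\int_\gamma\alpha=1 .
\end{equation}
The diffeomorphism \(\Psi_1\) fixes \(0\) and \(q\).

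\smallskip
\noindent\emph{Step 2. Adjusting the endpoint.}
For \(t\) positive and smaller than the radius of \(b\), choose a
diffeomorphism \(\Theta_t\), isotopic to the identity with compact
support in \(b\setminus\{0\}\), such that \(\Theta_t(q)=-te\). As
\(\alpha\) vanishes on \(b\), we have \(\Theta_t^*\alpha=\alpha\). Set
\[
 \Phi_t=\Theta_t\circ\Psi_1,\qquad Q=\Psi_1(K)\cup\overline b .
\]
Then \(\Phi_t(K)\subset Q\). The set \(Q\) misses \(N\), because \(K\)
misses \(N\) and \(\Psi_1\) is the identity on \(N\).

\smallskip
\noindent\emph{Step 3. The four properties.}
By \eqref{eq:kappa}, \(\Phi_t^*\alpha=\alpha+d\kappa\), and
\(\alpha=0\) near \(K\). There we obtain
\[
 dF_t(v)=d\Phi_t(v)+t\,\alpha\bigl(d\Phi_t(v)\bigr)e
        =L_t\bigl(d\Phi_t(v)\bigr),
\]
which is (a). Property (b) holds since \(H\cap V=\varnothing\). The
path \(\Phi_t(C)\) lies in \(\Psi_1(C)\cup\overline b\), a compact
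subset of \(\widehat H\) that does not depend on \(t\). As
\(|F_t-\Phi_t|\le t\|\kappa\|_\infty\), property (c) holds for small
\(t\). Finally, \(F_t(0)=0\) and \(F_t(q)=-te+te=0\).
\end{proof}

We now define
\begin{equation}\label{eq:Bt}
 B_t=\Phi_t(K),\qquad p_t=\Phi_t(0)=0,\qquad q_t=\Phi_t(q)=-te .
\end{equation}
By (a), the map
\begin{equation}\label{eq:Gt}
 G_t=F_t\circ\Phi_t^{-1},\qquad G_t(x)=x+t\rho_t(x)e,\qquad
 \rho_t=\kappa\circ\Phi_t^{-1},
\end{equation}
satisfies \(d\rho_t=\alpha\) and \(dG_t=L_t\) near \(B_t\). It is
therefore a \(J_t\)-holomorphic immersion near \(B_t\).

\section{Meromorphic extension outside a polar set of slices}
\label{sec:extension}

The purpose of this section is to extend a holomorphic map from \(H\)
to a compact complex \(n\)-manifold over most of \(\widehat H\). We
first state the two results on which the argument rests. We write
\(dd^c=i\partial\bar\partial\), and meromorphic maps are understood in
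the sense of Remmert.

\subsection{Gauduchon metrics and the continuity principle}

By Gauduchon's theorem \cite{Gauduchon1977}, every compact complex
manifold of dimension \(k+1\) has a Hermitian metric whose fundamental
form \(\omega\) satisfies
\begin{equation}\label{eq:gauduchon}
 dd^c(\omega^k)=0 .
\end{equation}
The second result is Ivashkovich's continuity principle for a
one-dimensional parameter. It requires no condition on the metric.

\begin{theorem}[{\cite[Section~1]{Ivashkovich2004}}]
\label{thm:continuity}
Let \(X\) be a compact Hermitian manifold, let \(\Delta\subset\C\) be a
disc centred at \(s_0\), and let \(0<r<R\). Let \(f\) be a holomorphic
map to \(X\) from a neighbourhood of
\(\overline\Delta\times(\overline{P_R}\setminus P_r)\) in
\(\C\times\C^k\). Suppose that \(s_\nu\to s_0\), with
\(s_\nu\ne s_0\), that each \(f(s_\nu,\cdot)\) extends meromorphically
to \(P_R\), and that the graphs of these extensions in \(P_R\times X\)
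have uniformly bounded volume. Then \(f\) extends meromorphically to
\(U\times P_R\) for some neighbourhood \(U\) of \(s_0\).
\end{theorem}

\subsection{The extension}

\begin{proposition}\label{prop:extension}
Let \(X\) be a compact complex manifold of dimension \(n=k+1\), and let
\(f:H\to X\) be holomorphic. There is a subharmonic function
\(u\not\equiv-\infty\) on \(D\) such that \(E=\{u=-\infty\}\) is closed
in \(D\), is disjoint from \(D_0\), and \(f\) extends meromorphically
to \((D\setminus E)\times P_3\).
\end{proposition}

\begin{proof}
Let \(W\) be the set of points of \(D\) having a neighbourhood \(U\)
such that \(f|_{U\times A}\) extends meromorphically to
\(U\times P_3\). This set is open and contains \(D_0\). By uniqueness
of meromorphic continuation, the local extensions define a meromorphic
map \(\widehat f\) on \(W\times P_3\), equal to \(f\) on
\(D_0\times P_3\). We shall find a harmonic function on \(W\) that
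tends to \(+\infty\) at each boundary point of \(W\) in \(D\).

\smallskip
\noindent\emph{Step 1. The slice integrals.}
Let \(Y\) be a resolution of the graph of \(\widehat f\) that is an
isomorphism over the regular locus of the graph. It has a proper
holomorphic map \((s,w):Y\to W\times P_3\) and a holomorphic map to
\(X\). The first map is an isomorphism over the set where
\(\widehat f\) is holomorphic, in particular over \(W\times A\). We use
the same symbols for forms and their pull-backs to \(Y\). By Sard's
theorem, almost every \(s\in W\) is a regular value of \(Y\to W\). For
such \(s\), the fibre \(Y_s\) is a complex \(k\)-manifold, proper over
\(P_3\).

Choose \(\omega\) on \(X\) as in \eqref{eq:gauduchon}, and put
\(\beta=dd^c|w|^2\). Fix \(\chi\in C_c^\infty(P_3)\) with
\(0\le\chi\le1\) and \(\chi=1\) near \(\overline{P_2}\). Then
\(\supp d\chi\) is a compact subset of \(A\). For regular values \(s\),
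define
\[
 v_j(s)=\int_{Y_s}\chi\,\beta^j\wedge\omega^{k-j}\ge0,
 \qquad 0\le j\le k .
\]
The slice \(\{s\}\times P_3\) is not contained in the indeterminacy
set, so \(\widehat f(s,\cdot)\) is a meromorphic map on \(P_3\). Outside
a proper analytic subset, its graph is an open subset of \(Y_s\). Its
volume over \(P_2\), for the metric \(\beta+\omega\), is therefore at
most
\begin{equation}\label{eq:volume}
 \frac1{k!}\sum_{j=0}^k\binom kj v_j(s).
\end{equation}

\smallskip
\noindent\emph{Step 2. All the integrals are controlled by \(v_0\).}
Let \(D'\Subset D\). We claim that there is a constant \(c\) with
\begin{equation}\label{eq:mixed}
 v_j(s)\le c\,\bigl(1+v_{j-1}(s)\bigr),\qquad 1\le j\le k,
\end{equation}
for all regular values \(s\in W\cap D'\). Since \(\chi\) has compact
support on \(Y_s\) and \(\beta\) is closed, Stokes' theorem gives
\[
 v_j(s)=\int_{Y_s}|w|^2\,\beta^{j-1}\wedge dd^c(\chi\,\omega^{k-j}).
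\]
Expand the last factor. The terms containing a derivative of \(\chi\)
are integrals, over \(\{s\}\times\supp d\chi\), of smooth forms on
\(D\times A\) determined by the original map \(f\). They are bounded
uniformly for \(s\in D'\). The remaining term is
\[
 \int_{Y_s}\chi\,|w|^2\,\beta^{j-1}\wedge dd^c(\omega^{k-j}).
\]
At each point of \(X\), the form \(\omega^{k-j+1}\) is interior to the
cone of strongly positive forms of its bidegree. By compactness of
\(X\), there is \(c'>0\) for which
\[
 c'\omega^{k-j+1}-dd^c(\omega^{k-j})
\]
is strongly positive. This property is preserved by holomorphic
pull-back and by multiplication with \(\beta^{j-1}\); see
\cite[Chapter~III, Section~1]{Demailly}. Since \(0\le|w|^2\le9k\), the
remaining term is at most \(9kc'\,v_{j-1}(s)\). This proves
\eqref{eq:mixed}.

\smallskip
\noindent\emph{Step 3. The harmonic function.}
By \eqref{eq:gauduchon}, the form \(dd^c(\chi\,\omega^k)\) vanishes
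wherever \(\chi\) is locally constant. Integration along \(A\)
therefore defines a smooth real two-form
\[
 \vartheta=\int_A dd^c\bigl(\chi\,f^*\omega^k\bigr)
\]
on the \emph{whole} disc \(D\). By Fubini's theorem, \(v_0\) is locally
integrable on \(W\), and for \(\varphi\in C_c^\infty(W)\),
\[
 \int_W v_0\,dd^c\varphi
 =\int_Y dd^c\varphi\wedge\chi\,\omega^k
 =\int_Y\varphi\,dd^c(\chi\,\omega^k)
 =\int_W\varphi\,\vartheta .
\]
Choose a smooth real function \(g\) on \(D\) with \(dd^cg=\vartheta\).
Weyl's lemma gives a harmonic function \(h\) on \(W\) such that
\begin{equation}\label{eq:harmonic}
 v_0=g+h\quad\text{almost everywhere on }W .
\end{equation}

\smallskip
\noindent\emph{Step 4. Behaviour at the boundary of \(W\).}
Let \(s_0\in D\cap\partial W\). We show that \(h(s)\to+\infty\) as
\(s\to s_0\) in \(W\). Otherwise \(h\) is bounded above along a
sequence \(s_\nu\to s_0\) in \(W\). As \(h\) is continuous, we may move
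each \(s_\nu\) slightly, so that it is a regular value at which
\eqref{eq:harmonic} holds. The numbers \(v_0(s_\nu)\) are then bounded.
By \eqref{eq:mixed} and \eqref{eq:volume}, so are the volumes of the
graphs of \(\widehat f(s_\nu,\cdot)\) over \(P_2\).

Apply Theorem~\ref{thm:continuity} with \(r=\frac32\) and \(R=2\). It
gives a meromorphic extension on \(U\times P_2\), for a disc \(U\)
about \(s_0\). This extension agrees with \(f\) on the connected set
\(U\times(P_2\setminus\overline{P_1})\), so together they extend
\(f|_{U\times A}\) to \(U\times P_3\). Hence \(s_0\in W\), which is
impossible because \(W\) is open.

\smallskip
\noindent\emph{Step 5. Conclusion.}
Define \(u=-h\) on \(W\) and \(u=-\infty\) on \(E=D\setminus W\). By
Step~4, \(u\) is upper semicontinuous. It satisfies the local
sub-mean-value inequality at points of \(W\) by harmonicity, and
trivially at points of \(E\). Thus \(u\) is subharmonic on \(D\), and
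it is finite on \(D_0\).
\end{proof}

\section{The obstruction to closing up}\label{sec:proof}

We now combine the two preceding sections. The set removed in
Proposition~\ref{prop:extension} is too small to disconnect a domain
spread over \(\widehat H\). A holomorphic map on such a domain is
therefore determined everywhere by one single-valued map on the base.

\subsection{Domains spread over the hull}

\begin{proposition}\label{prop:fibres}
Let \(\Omega\) be a connected complex manifold, and let
\(\pi:\Omega\to\widehat H\) be a local biholomorphism with a
holomorphic section \(\sigma:H\to\Omega\). Every holomorphic map
\(f\) from \(\Omega\) to a compact complex manifold \(X\) of dimension
at most \(n\) is constant on the fibres of \(\pi\).
\end{proposition}

\begin{proof}
We may assume that \(X\) is connected. After multiplying it by a
projective space, we may assume that \(\dim X=n\). Apply
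Proposition~\ref{prop:extension} to \(f\circ\sigma\). Let
\(\widehat f\) be the extension, and let
\(I\subset(D\setminus E)\times P_3\) be its indeterminacy set.

The set \(\pi^{-1}(E\times P_3)\) is closed in \(\Omega\). It is the
\(-\infty\) locus of the plurisubharmonic function
\(u\circ s\circ\pi\), which is not identically \(-\infty\). Its
complement is therefore connected and dense
\cite[Chapter~I, Section~5]{Demailly}. Removing the proper analytic
subset \(\pi^{-1}(I)\) from this complement leaves a connected dense
open set \(\Omega'\).

The maps \(f\) and \(\widehat f\circ\pi\) are holomorphic on
\(\Omega'\) and agree on the open set \(\sigma(D_0\times P_3)\). By the
identity theorem,
\[
 f=\widehat f\circ\pi\quad\text{on }\Omega' .
\]
Suppose that \(\pi(x)=\pi(y)=z\). Let \(\sigma_x,\sigma_y\) be local
sections of \(\pi\) through \(x,y\), defined on a common ball about
\(z\). Both \(f\circ\sigma_x\) and \(f\circ\sigma_y\) equal
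\(\widehat f\) on a dense subset of this ball. By continuity they agree
at \(z\), so \(f(x)=f(y)\).
\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take \(J_t\) from \eqref{eq:Jt} and \(B_t,p_t,q_t\) from \eqref{eq:Bt}.
All the balls lie in \(Q\), and the immersion in part~(1) is the map
\(G_t\) of \eqref{eq:Gt}.

For part~(2), use \(\Phi_t\) to identify \((\Int B_t,J_t)\) with
\((\Int K,F_t^*J_0)\). By properties (b) and (c) of
Proposition~\ref{prop:construction}, the connected set \(H\cup C\) lies
in the open set \(\Int K\cap F_t^{-1}(\widehat H)\). Let \(\Omega\) be
the component containing it. Then \(F_t:\Omega\to\widehat H\) is a local
biholomorphism, and by (b) the inclusion of \(H\) is a holomorphic
section. By (d), the points \(0,q\in\Omega\) lie in the same fibre.
Proposition~\ref{prop:fibres} gives \(f(p_t)=f(q_t)\).

Suppose finally that \((\Int B_t,J_t)\) were an open subset of a
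compact complex space, which we may take to be reduced. It would lie
in the regular locus of one irreducible component, of dimension \(n\).
Resolving that component without changing its regular locus, we would
obtain an injective holomorphic map to a compact complex
\(n\)-manifold. This contradicts part~(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:relative}]
\noindent\emph{Part (1).}
A homotopy supported near a point of \(U\) makes \(J\) constant in some
smooth chart, hence integrable there. If \(J\) is integrable on \(U\),
this step is omitted. After rescaling, a holomorphic chart inside
\(U\) has image containing \(Q\cup\overline O\). In this chart, replace
\(J_0\) by \(J_t\) and take \(B=B_t\). The path
\((J_\tau)_{0\le\tau\le t}\) is the required homotopy, and
\(J_t\to J_0\) smoothly as \(t\to0\).

\smallskip
\noindent\emph{Part (2).}
Fix a small \(t>0\). The pair \((F_t,\,L_t\circ d\Phi_t)\) is a formal
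immersion of \(\C^n\) into itself, that is, a map covered by a fibrewise
isomorphism of tangent bundles. It is a genuine immersion near \(K\).
The pairs \((\Phi_t+\tau\kappa e,\,L_\tau\circ d\Phi_t)\), with \(\tau\)
decreasing from \(t\) to \(0\), followed by the isotopy from \(\Phi_t\)
to the identity, give a compactly supported homotopy of formal
immersions to the identity. Using a rescaled holomorphic chart, we
regard all of these as formal immersions \(M\to M\).

The set \(M\setminus K\) is connected and has noncompact closure. By
Gromov's relative \(h\)-principle for open manifolds
\cite[Section~7.2]{EliashbergMishachev2002}, our formal immersion is
homotopic, relative to \(K\), to an immersion \(F:M\to M\). The
structure \(F^*J\) is integrable, and \((\Int K,F^*J)\) is
biholomorphic to \((\Int B_t,J_t)\). Pulling back \(J\) along the
homotopy of formal immersions joins \(F^*J\) to \(J\).
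\end{proof}

\section{Embedding in a twistor space}\label{sec:twistor}

It remains to prove Proposition~\ref{prop:twistor}. We show that the
overlapping sheets of \(B_t\) are separated in the infinite cyclic
cover of \(S^{2n}\setminus\Sigma\), and then place the ball in a closed
conformally flat manifold. Failures of Hartogs extension for maps from
surfaces to compact threefolds go back to Kato \cite{Kato1990}.

Recall that the twistor space of an oriented Riemannian
\(2n\)-manifold \(S\) is the bundle \(Z\to S\) of orthogonal complex
structures on the tangent spaces that induce the given orientation.
Its fibre is \(\mathrm{SO}(2n)/\mathrm U(n)\). It has a natural almost
complex structure, which depends only on the conformal class and is
integrable if \(S\) is conformally flat
\cite{AHS1978,OBrianRawnsley1985}. In that case
\(\dim_\C Z=n+n(n-1)/2=n(n+1)/2\). A local orthogonal complex structure
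that induces the orientation and is parallel for a metric in the
conformal class defines a horizontal, hence holomorphic, section.

\begin{proof}[Proof of Proposition~\ref{prop:twistor}]
\noindent\emph{Step 1. Separating the sheets.}
Put \(a=\|\kappa\|_\infty\), and take \(t\) so small that
\[
 t\|\alpha\|_\infty<1,\qquad 4ta<\operatorname{dist}(Q,N).
\]
The immersion \(G_t\) of \eqref{eq:Gt} moves points of
\(B_t\subset Q\) by at most \(ta\), so its image misses \(N\). Since
\(B_t\) is simply connected, \eqref{eq:conformal} gives a lift
\[
 \widetilde G_t:B_t\longrightarrow\HH^{2n-1}\times\R .
\]
We claim that this lift is injective.

Let \(x\ne y\) be points of \(B_t\) with \(G_t(x)=G_t(y)\). Then
\begin{equation}\label{eq:overlap}
 |x-y|=t\,|\rho_t(y)-\rho_t(x)|\le2ta .
\end{equation}
Choose a path \(\delta\) in \(B_t\) from \(x\) to \(y\), and close it
up by the straight segment from \(y\) to \(x\). The resulting loop
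\(\gamma\) misses \(N\). Since \(d\rho_t=\alpha\) on \(B_t\),
Lemma~\ref{lem:form} gives
\[
 \operatorname{lk}(\gamma)=\rho_t(y)-\rho_t(x)-\int_{[x,y]}\alpha .
\]
If this number were zero, \eqref{eq:overlap} would give
\(|x-y|\le t\|\alpha\|_\infty|x-y|\), which is impossible. So
\(\operatorname{lk}(\gamma)\ne0\).

Move \(\delta\) linearly to the loop \(G_t\circ\delta\), keeping its
endpoints joined by a segment. This homotopy stays within distance
\(3ta\) of \(Q\), so it avoids \(\Sigma\). Hence
\(\operatorname{lk}(G_t\circ\delta)\ne0\), and the lift of this loop is
not closed. Thus \(\widetilde G_t(x)\ne\widetilde G_t(y)\), proving the
claim.

\smallskip
\noindent\emph{Step 2. A compact quotient.}
Choose a torsion-free cocompact lattice \(\Lambda\) of
orientation-preserving isometries of \(\HH^{2n-1}\) \cite{Borel1963}.
Let \(T\) be the projection of \(\widetilde G_t(B_t)\) to
\(\HH^{2n-1}\). As \(T\) is compact, only finitely many nontrivial
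elements of \(\Lambda\) move it to a set meeting \(T\). A finitely
generated linear group is residually finite, so we may replace
\(\Lambda\) by a subgroup of finite index containing none of these
elements. For a large integer \(m\), the map \(\widetilde G_t\) then
induces an embedding of \(B_t\) in the closed conformally flat manifold
\[
 S=(\Lambda\backslash\HH^{2n-1})\times\R/m\Z .
\]

\smallskip
\noindent\emph{Step 3. The holomorphic section.}
Orient \(S\) so that this embedding preserves the orientation given by
\(J_t\). On \(\Int B_t\), the conformal class of \(S\) contains the
pull-back of the Euclidean metric by \(G_t\). The structure
\(J_t=G_t^*J_0\) is orthogonal and parallel for that metric. It
therefore defines a holomorphic section over \(\Int B_t\) of the
twistor space \(Z\) of \(S\). The manifold \(Z\) is compact, and this
section is the required embedding.
\end{proof}

\begin{remark}
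No target of this kind can be K\"ahler. By Ivashkovich's theorem
\cite{Ivashkovich1992}, a holomorphic map from \(H\) to a compact
K\"ahler manifold of any dimension extends meromorphically to its
envelope of holomorphy \(\widehat H\). The proof of
Proposition~\ref{prop:fibres} then applies with \(E=\varnothing\), and
again gives \(f(p_t)=f(q_t)\).
\end{remark}

\end{document}
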